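\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{Prob*}{Problem}

\begin{document}

\title[Intermediate growth and the ergodic Roth theorem]{Odometers generating a group of intermediate growth and the failure of the ergodic Roth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pairs of conjugate odometers, with arbitrarily large bases, which generate groups of subexponential growth.

With their help we answer in the negative the question, going back to Bergelson and Leibman, whether the ergodic Roth theorem extends to groups of intermediate growth. There are two weakly mixing, zero entropy transformations which generate such a group and whose double averages diverge. We also show that every non-torsion Grigorchuk group of intermediate growth has an action without double recurrence, and an action with divergent fourfold averages.
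\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set, and let $v(n)$ be the number of its elements of word length at most $n$. The group has \textbf{polynomial growth} if $v(n)=O(n^D)$ for some $D$, and \textbf{subexponential growth} if $\frac1n\ln v(n)\to0$. It has \textbf{intermediate growth} if its growth is subexponential but not polynomial. Subexponential growth passes to finitely generated subgroups, to quotients and to finite direct products.

Gromov \cite{Gro81} proved that a group of polynomial growth has a nilpotent subgroup of finite index, and Grigorchuk \cite{Gri84} found the first groups of intermediate growth. Our first result gives a family of groups of subexponential growth. Its useful feature is that the bases $m_k$ may increase as fast as we wish.

\begin{thm}\label{thm:growth}
Let $(m_k)_{k\geq1}$ be any sequence of odd integers with $m_k\geq7$. Let $\Omega=\prod_{k\geq1}\{0,\ldots,m_k-1\}$, and let $h:\Omega\to\Omega$ exchange the digits $1$ and $2$ in every coordinate. There is a homeomorphism $t$ of $\Omega$, conjugate to the odometer with bases $(m_k)$, such that $t$ and $hth$ generate a group of subexponential growth.
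\end{thm}

Now let $T,S$ be invertible measure preserving transformations of a probability space $(X,\X,\mu)$, and for $f,g\in L^\infty(\mu)$ consider the \textbf{double averages}
\begin{equation}\label{eq:double}
\frac1N\sum_{n=1}^{N}f\circ T^n\cdot g\circ S^n.
\end{equation}
Their $L^2$ convergence for commuting $T$ and $S$ is due to Conze and Lesigne \cite{CL84}. Bergelson and Leibman obtained the following nilpotent Roth theorem.

\begin{thm*}\cite{BL02}
Suppose that $T$ and $S$ generate a nilpotent group. Then the averages \eqref{eq:double} converge in $L^2(\mu)$. Moreover, if $\mu(A)>0$, then $\mu(A\cap T^{-n}A\cap S^{-n}A)>0$ for some $n\in\N$.
\end{thm*}

Both conclusions hold for any number of transformations, by Leibman \cite{Lei98} and Walsh \cite{Wal12}. They also hold when $\langle T,S\rangle$ has polynomial growth. Indeed, by Gromov's theorem some powers $T^r,S^r$ then generate a nilpotent group, and one splits $n$ into residue classes modulo $r$. In the other direction, Bergelson and Leibman gave counterexamples to recurrence and to convergence for every finitely generated solvable group of exponential growth \cite{BL04}. They raised the question of what happens for groups such as Grigorchuk's. Its two halves are listed as Problems 43 and 44 in the recent survey of Kuca.

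\begin{Prob*}\cite{BL02,Kuc26}
Do multiple recurrence and the $L^2$ convergence of multiple ergodic averages hold for transformations which generate a group of intermediate growth?
\end{Prob*}

Another line of work, started by Frantzikinakis and Host \cite{FH23}, restricts the entropy of $T$ and $S$ and places no condition on the group. Zero entropy pairs with divergent averages were found by Huang, Shao and Ye \cite{HSY24a,HSY24b}, Austin \cite{Aus24}, Ryzhikov \cite{Ryz24a}, and Kosloff and Sanadhya \cite{KS24}. Zero entropy pairs without double recurrence appear in \cite{KS24,Ryz24b,KS25}. As far as we know, no counterexample of either kind was known to generate a group of subexponential growth, whatever the entropy or the number of transformations.

We show that both halves of the problem have a negative answer, already for two transformations. For convergence one can have zero entropy at the same time.

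\begin{thm}\label{thm:main}
There exist weakly mixing, zero entropy, invertible measure preserving transformations $T,S$ of a standard probability space $(X,\X,\mu)$, and $A\in\X$, such that $\langle T,S\rangle$ has intermediate growth and, for every non-constant $p\in\Z[n]$ with $p(0)=0$, the limit
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mu\big(T^{-p(n)}A\cap S^{-p(n)}A\big)
\]
does not exist. In particular, for $f=g=1_A$ the averages \eqref{eq:double} do not converge, even weakly.
\end{thm}

For recurrence, Grigorchuk's own groups suffice. Let $K$ be the Klein four-group and let $\omega=(\omega_j)_{j\geq1}$ be a sequence of non-trivial homomorphisms $K\to\Z/2\Z$. There are three such homomorphisms. The \textbf{Grigorchuk group} $G_\omega$ acts on $\{0,1\}^\N$. It is generated by the map $a$ which flips the first digit, and by the elements $e\in K$, which fix $111\ldots$ and otherwise act by
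\begin{equation}\label{eq:grig}
e\big(1^{j-1}0\,x\,y\big)=1^{j-1}0\,\big(x+\omega_j(e)\big)\,y,\qquad j\geq1,\ x\in\Z/2\Z,\ y\in\{0,1\}^\N.
\end{equation}

\begin{thm*}\cite{Gri84}
If $\omega$ is not eventually constant, then $G_\omega$ has intermediate growth. If it is eventually constant, then $G_\omega$ is virtually abelian. If all three homomorphisms occur infinitely often, then $G_\omega$ is a torsion group.
\end{thm*}

In a torsion group every sequence $n\mapsto T^n$ is periodic, so recurrence and convergence are trivial. This leaves the case where exactly two homomorphisms occur infinitely often, which includes the Grigorchuk--Erschler group.

\begin{thm}\label{thm:rec}
Suppose that exactly two homomorphisms occur infinitely often in $\omega$. There exist a measure preserving action of $G_\omega$ on a standard probability space $(X,\X,\mu)$, two transformations $T,S$ of this action, and $A\in\X$ with $\mu(A)=\frac1{16}$, such that
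\[
T^{-n}A\cap S^{-n}A=\emptyset\qquad\text{for all }n\in\Z\setminus\{0\}.
\]
The group $\langle T,S\rangle$ has intermediate growth.
\end{thm}

\begin{thm}\label{thm:four}
Let $\omega$ be as in Theorem \ref{thm:rec} and let $F\subset\Z$. There exist a measure preserving action of $G_\omega$ on a standard probability space $(X,\X,\mu)$, transformations $T_1,\ldots,T_4$ of this action, and measurable $f_1,\ldots,f_4:X\to\{-1,1\}$ such that for all $n\in\Z$,
\[
\int_X\prod_{i=1}^4f_i\circ T_i^n\,d\mu=\begin{cases}0,&n\in F,\\1,&n\notin F.\end{cases}
\]
\end{thm}

Thus a Grigorchuk group of intermediate growth satisfies the multiple recurrence theorem if and only if it is a torsion group. Taking $F\subset\N$ without density shows that the same is true of the multiple convergence theorem. We do not decide whether averages with two or three terms converge for the non-torsion groups $G_\omega$ themselves. The product of the systems in Theorems \ref{thm:main} and \ref{thm:rec} is a single pair which generates a group of intermediate growth and violates both conclusions of the nilpotent Roth theorem.

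Our starting point is the mechanism of \cite{KS24}, which develops an idea from \cite{HSY24b}. There $T$ reads a random scenery along a path built scale by scale over a rotation. The map $S$ is the conjugate of $T$ by a rearrangement of the scenery, and this rearrangement dictates the times at which the two maps read the same site. We use the same mechanism, but need a rearrangement which leaves many relations between $T$ and $S$. In Theorem \ref{thm:main} the rotation is the odometer $t$ and the rearrangement is $h$. In Theorems \ref{thm:rec} and \ref{thm:four} the rearrangements are elements of $K$, and the sites are germs.

\subsubsection*{Notation}
We write $\N=\{1,2,\ldots\}$. Maps are composed from right to left. For $\theta\in\Z/q\Z$, $\|\theta\|$ is the least absolute value of an integer representing $\theta$.

\section{Construction of the odometer in Theorem \ref{thm:growth}}\label{sec:construction}

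Put $D_k=\{0,\ldots,m_k-1\}$ and $\Omega_k=\prod_{j\geq k}D_j$, so that $\Omega=\Omega_1$. Put $q_0=1$ and $q_k=m_1\cdots m_k$. Writing $m=m_k$, define four involutions of $D_k$ by
\begin{align*}
\bar a&=(1\ 2)(3\ 4)\cdots(m-2\ \ m-1),\\
\bar b&=(0\ 1)(2\ 3)\,(4\ 5)\cdots(m-3\ \ m-2),\\
\bar c&=(0\ 2)(1\ 3)\,(4\ 5)\cdots(m-3\ \ m-2),\\
\bar d&=(0\ 3)(1\ 2).
\end{align*}
The last three, with the identity, form a Klein four-group. We call $0\in D_k$ the \textbf{gate} of the letter $a$, and $m_k-1\in D_k$ the gate of the letters $b,c,d$. Each of the four permutations fixes its gate.

For $e\in\{a,b,c,d\}$, let $e_k:\Omega_k\to\Omega_k$ apply $\bar e$ to the first digit which is not the gate of $e$, if there is one, and leave all other digits alone. Equivalently, for $x\in D_k$ and $y\in\Omega_{k+1}$,
\begin{equation}\label{eq:recursion}
e_k(x,y)=\begin{cases}(x,e_{k+1}y),&\text{if $x$ is the gate of $e$},\\(\bar ex,y),&\text{otherwise}.\end{cases}
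\end{equation}
These maps are involutive homeomorphisms, and $\{1,b_k,c_k,d_k\}$ is a Klein four-group. Let $G_k=\langle a_k,b_k,c_k,d_k\rangle$. We drop the index of a generator when the space is clear, and define
\[
t:=ab\in G_1,\qquad s:=ac\in G_1.
\]
The transposition $(1\ 2)$ fixes both gates, commutes with $\bar a$, and conjugates $\bar b$ to $\bar c$. Hence $hah=a$, $hbh=c$, and
\begin{equation}\label{eq:conj}
s=hth.
\end{equation}

Part (a) of the next proposition says that $t$ is conjugate to the odometer. Parts (b) and (c) will be used in Section \ref{sec:div}.

\begin{prop}\label{prop:odometer}
There are surjections $\theta_k:\Omega\to\Z/q_k\Z$, $k\in\N$, such that for every $x\in\Omega$:
\begin{enumerate}[label=(\alph*)]
\item $\theta_k(x)$ and $(x_1,\ldots,x_k)$ determine each other, $\theta_{k+1}(x)\equiv\theta_k(x)\pmod{q_k}$, and $\theta_k(tx)=\theta_k(x)+1$.
\item $x_kq_{k-1}\leq2\|\theta_k(x)\|\leq(x_k+1)q_{k-1}$.
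\item If $2\leq x_k\leq m_k-3$, then $t^{q_{k-1}}x$ is obtained from $x$ by replacing $x_k$ with $x_k+2$ or $x_k-2$.
\end{enumerate}
\end{prop}

The proof uses the reflected Gray code. Let $\Lambda_k:\Z\to D_k$ be the $2m_k$-periodic function with $\Lambda_k(u)=u$ for $0\leq u<m_k$ and $\Lambda_k(u)=2m_k-1-u$ for $m_k\leq u<2m_k$. It maps each \emph{block} $\{rm_k,\ldots,(r+1)m_k-1\}$ monotonically onto $D_k$. Define $\phi:\Z\to\Omega$ by
\[
\phi(z)_k=\Lambda_k\big(\lfloor z/q_{k-1}\rfloor\big).
\]

\begin{lemma}\label{lem:gray}
We have $\phi(z+1)=b\phi(z)$ for even $z$, and $\phi(z+1)=a\phi(z)$ for odd $z$.
\end{lemma}

\begin{proof}
Let $e=b$ if $z$ is even and $e=a$ if $z$ is odd. For $z=-1$ both sides are the zero sequence. Otherwise let $j$ be the least index with $q_j\nmid z+1$. We compare the $k$-th digits of $\phi(z)$ and $\phi(z+1)$, recalling that every $q_k$ is odd.

If $k<j$, write $z+1=rq_k$. The two digits are $\Lambda_k(rm_k-1)$ and $\Lambda_k(rm_k)$. Both equal $m_k-1$ when $r$ is odd, and both equal $0$ when $r$ is even. So both are the gate of $e$.

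If $k=j$, the digits are $\Lambda_j(u)$ and $\Lambda_j(u+1)$, where $u+1=(z+1)/q_{j-1}$. Here $u\equiv z\pmod2$, and $u,u+1$ lie in one block. So the two digits form a pair $\{v,v+1\}$ with $v\equiv z\pmod 2$, and $\bar e$ exchanges them.

If $k>j$, then $q_{k-1}\nmid z+1$ and the digits agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odometer}]
By Lemma \ref{lem:gray}, $t\phi(2i)=\phi(2i+2)$ for all $i\in\Z$. The first $k$ digits of $\phi(2i)$ depend only on $i$ modulo $q_k$. We check that the resulting map $\Z/q_k\Z\to D_1\times\cdots\times D_k$ is onto, and hence bijective.

As $\Lambda_j$ is injective on blocks, $\lfloor z/q_j\rfloor$ and $\phi(z)_j$ determine $\lfloor z/q_{j-1}\rfloor$. So the sequences $\phi(z)$ with $0\leq z<q_k$ have distinct prefixes of length $k$, and every prefix occurs. Moreover $\phi(-1-z)=\phi(z)$, and one of $z$ and $-1-z$ is even. This proves surjectivity.

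Let $\theta_k(x)$ be the class of those $i$ for which $x$ and $\phi(2i)$ share their first $k$ digits. The points $\phi(2i)$ are dense in $\Omega$ and $t$ is continuous, so (a) follows.

For (b), represent $\theta_k(x)$ by $i$ with $|i|<q_k/2$. Put $z=2i$ if $i\geq0$ and $z=-1-2i$ if $i<0$. Then $0\leq z<q_k$, so $x_k=\lfloor z/q_{k-1}\rfloor$. Since $z\leq2|i|\leq z+1$, we get (b).

By density and continuity it is enough to prove (c) for $x=\phi(z)$ with $z$ even. Then $t^{q_{k-1}}x=\phi(z+2q_{k-1})$. For $j<k$ the argument of $\Lambda_j$ changes by a multiple of $2m_j$. The argument of $\Lambda_k$ increases by $2$, and by the assumption on $x_k$ it stays in its block. Thus the $k$-th digit changes by $\pm2$, while $\lfloor z/q_k\rfloor$ and all later digits are unchanged.
\end{proof}

\section{Proof of Theorem \ref{thm:growth}}

We show that every $G_k$ has subexponential growth. The method is Grigorchuk's length reduction \cite{Gri84}, in the form used by Bartholdi and Pochon \cite{BP09} and Francoeur \cite{Fra20}, where the words which barely contract are counted separately. Their criteria concern trees of constant degree. We give a direct proof, whose point is that the amount of contraction does not depend on $m_k$.

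By \eqref{eq:recursion}, every $g\in G_k$ has the form
\[
g(x,y)=(\bar gx,g_xy),\qquad x\in D_k,\ y\in\Omega_{k+1},
\]
where $\bar g$ is a permutation of $D_k$ and $g_x\in G_{k+1}$. Let $|\cdot|$ denote word length with respect to $a,b,c,d$. A word is \textbf{reduced} if its letters belong alternately to $\{a\}$ and to $\{b,c,d\}$. Every shortest word for an element is reduced. For a reduced word $w=e^{(n)}\cdots e^{(1)}$ put
\[
\kappa(w)=\#\big\{3\leq j\leq n:\ e^{(j)}\neq e^{(j-2)}\big\}.
\]

\begin{lemma}\label{lem:contract}
If $g\in G_k$ is represented by a reduced word $w$ of length $n$, then
\[
\sum_{x\in D_k}|g_x|\leq n+2-\frac{\kappa(w)}2.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $v_k(n)$ be the size of the ball of radius $n$ in $G_k$. By submultiplicativity $\beta_k=\lim_n\frac1n\ln v_k(n)$ exists, and $\beta:=\sup_k\beta_k\leq\ln5$. In view of \eqref{eq:conj} and Proposition \ref{prop:odometer}(a), it suffices to prove that $\beta=0$.

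Fix $k\in\N$, $0<\rho<\frac12$ and $\epsilon>0$, and write $m=m_k$. Choose a shortest word for each element of $G_k$ of length $n\geq2$.

A reduced word is determined by its first two letters, the indices counted by $\kappa$, and one of two new letters at each such index. So the number of chosen words with $\kappa(w)\leq\rho n$ is at most
\[
6\sum_{r\leq\rho n}\binom nr2^r\leq6e^{\eta(\rho)n},\qquad\eta(\rho):=\rho\ln\frac2\rho+(1-\rho)\ln\frac1{1-\rho}.
\]

For each remaining element $g$, Lemma \ref{lem:contract} gives $\sum_x|g_x|\leq(1-\rho/2)n+2$. Choose $Q\geq1$ with $v_{k+1}(l)\leq Qe^{(\beta+\epsilon)l}$ for all $l\geq0$. Since $g$ is determined by $\bar g$ and the $g_x$, the number of these elements is at most
\[
m!\,(n+3)^m\,Q^m\exp\Big((\beta+\epsilon)\big((1-\rho/2)n+2\big)\Big).
\]
For fixed $k$, the factor in front of the exponential is polynomial in $n$. Letting $n\to\infty$ and then $\epsilon\to0$, we find that
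\[
\beta_k\leq\max\big\{\eta(\rho),\,(1-\rho/2)\beta\big\}.
\]
The right hand side does not depend on $k$, so it also bounds $\beta$. If $\beta>0$, this forces $\beta\leq\eta(\rho)$ for every $\rho$. That is impossible, because $\eta(\rho)\to0$ as $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
Write $m=m_k$ and $w=e^{(n)}\cdots e^{(1)}$. For $x\in D_k$ put $x(0)=x$ and $x(i)=\bar e^{(i)}x(i-1)$. Say that $x$ \emph{collects} the index $i$ if $x(i-1)$ is the gate of $e^{(i)}$. Since $x\mapsto x(i-1)$ is a permutation, each index is collected by exactly one $x$. By \eqref{eq:recursion}, $g_x$ is represented by the subword $w_x$ of the letters whose indices $x$ collects. So the words $w_x$ have total length $n$.

Call a pair of indices a \emph{return} if they give adjacent letters of some $w_x$, and these letters are both $a$ or both in $\{b,c,d\}$. A maximal run of letters of one kind in $w_x$ represents an element of length at most $1$. Therefore
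\begin{equation}\label{eq:returns}
\sum_x|g_x|\leq n-\#\{\text{returns}\}.
\end{equation}

Call an index $3\leq i\leq n-2$ a \emph{defect} if $e^{(i)}=d$ or $\{e^{(i-1)},e^{(i+1)}\}=\{b,c\}$. We claim that $(i-2,i+2)$ is then a return. Let $x$ collect $i-2$.

Suppose that $e^{(i)}=d$. Then $e^{(i\pm1)}=a$ and $e^{(i\pm2)}\in\{b,c,d\}$. As $\bar d$ fixes $m-2\geq5$, the points $x(i-2),\ldots,x(i+1)$ are
\[
m-1\ \xrightarrow{\ a\ }\ m-2\ \xrightarrow{\ d\ }\ m-2\ \xrightarrow{\ a\ }\ m-1.
\]
Suppose instead that $\{e^{(i-1)},e^{(i+1)}\}=\{b,c\}$. Then $e^{(i)}=e^{(i\pm2)}=a$, and these four points are
\[
0\xrightarrow{\ b\ }1\xrightarrow{\ a\ }2\xrightarrow{\ c\ }0\qquad\text{or}\qquad0\xrightarrow{\ c\ }2\xrightarrow{\ a\ }1\xrightarrow{\ b\ }0.
\]
In every case $x$ collects $i+2$ and none of $i-1,i,i+1$. This proves the claim.

At least $\kappa(w)-4$ indices $5\leq j\leq n-2$ satisfy $e^{(j)}\neq e^{(j-2)}$. For such a $j$ both letters lie in $\{b,c,d\}$. If one of them is $d$, its index is a defect. If not, $j-1$ is a defect. Each defect arises in this way from at most two values of $j$. So there are at least $(\kappa(w)-4)/2$ returns, and the lemma follows from \eqref{eq:returns}.
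\end{proof}

\begin{remark}
The simplest way to make averages diverge is to let two orbits agree exactly on longer and longer intervals, each followed by a disagreement, as in \cite{Ryz24a}. This always forces exponential growth, by an argument in the spirit of Milnor \cite{Mil68}. Suppose that bijections $P,R$ satisfy $Pz_i=Rz_i=z_{i+1}$ for $0\leq i<L$, and $Pz_L\neq Rz_L$. After cancellation on the left, two distinct positive words of length $L$ become $Pw$ and $Rw'$, with $w,w'$ of a common length $r<L$. These differ at $z_{L-r}$, so the $2^L$ words are distinct elements.

In our group, $t^n$ and $s^n$ agree at the zero sequence exactly when $\phi(2n)$ has no digit $1$ or $2$. This set of times is obtained from $\Z$ by deleting a periodic set at every scale, as in Oxtoby's example \cite{Oxt52}. It contains no long intervals, but when $m_k$ grows fast the deleted sets are thin.
\end{remark}

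\section{Divergence of double averages}\label{sec:div}

This section proves Theorem \ref{thm:main}. From now on the $m_k$ are primes, chosen inductively so that
\begin{equation}\label{eq:mk}
m_k>(100\,q_{k-1})^k.
\end{equation}
The scenery will be a Poisson process over an infinite invariant measure. Poisson suspensions were used to obtain zero entropy counterexamples by Ryzhikov \cite{Ryz24a}.

\subsection{Construction of the space of sites $(Y,\lambda)$}
Set
\[
C_k=\begin{cases}\{0\},&k\text{ odd},\\\{4,5,\ldots,k+3\},&k\text{ even},\end{cases}
\qquad Y_j=\prod_{k\leq j}D_k\times\prod_{k>j}C_k,
\]
and let $C=Y_0$ and $Y=\bigcup_{j\geq0}Y_j\subset\Omega$. On $Y_j$ take the product measure which gives mass $1/|C_k|$ to each permitted value of the $k$-th digit. These measures are consistent, and define a non-atomic $\sigma$-finite measure $\lambda$ on $Y$ with $\lambda(C)=1$.

Replacing one prefix by another of the same length preserves $Y$ and $\lambda$. Away from its sequence of gates, each generator of $G_1$ is a countable union of such replacements. So $G_1$ preserves $(Y,\lambda)$. The same is true of $h$, which on $Y_j$ only permutes the prefixes of length $j$. In particular $h$ fixes $C$ pointwise, and by \eqref{eq:conj},
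\begin{equation}\label{eq:varphi}
\varphi(n):=\lambda(t^nC\cap s^nC)=\lambda(t^nC\cap ht^nC).
\end{equation}

\begin{lemma}\label{lem:digits}
Let $k\geq2$ be even.
\begin{enumerate}[label=(\alph*)]
\item If $x\in Y_{k-1}$, then $\|\theta_{k+1}(x)\|\leq q_k/100$.
\item If $0.6\,q_k\leq|n|\leq0.9\,q_k$, then $\varphi(n)=0$.
\item If $|n|\leq q_k/4$ and $x\in C$, then $(t^nx)_j\notin\{1,2\}$ for every $j>k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use parts (a) and (b) of Proposition \ref{prop:odometer} throughout.

(a) Since $x_{k+1}=0$, the class $\theta_{k+1}(x)$ has a representative $i$ with $|i|\leq q_k/2$. This integer also represents $\theta_k(x)$. As $x_k\leq k+3$, we get
\[
|i|=\|\theta_k(x)\|\leq\tfrac12(k+4)q_{k-1}\leq q_k/100.
\]

(b) For $x\in C$, part (a) gives $q_k/2<\|\theta_{k+1}(t^nx)\|<q_k$. So every point of $t^nC$ has $(k+1)$-th digit $1$, and every point of $ht^nC$ has $(k+1)$-th digit $2$.

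(c) If $y_j\in\{1,2\}$, then
\begin{equation}\label{eq:bad}
\tfrac12q_{j-1}\leq\|\theta_j(y)\|\leq\tfrac32q_{j-1}.
\end{equation}
Let $j>k$, so that $|n|\leq q_{j-1}/4$. If $j$ is odd, (a) gives $\|\theta_j(t^nx)\|\leq(\frac1{100}+\frac14)q_{j-1}$. If $j$ is even, then $x_j\geq4$, so $\|\theta_j(t^nx)\|\geq(2-\frac14)q_{j-1}$. In both cases \eqref{eq:bad} fails for $y=t^nx$.
\end{proof}

Part (b) provides long intervals on which $\varphi$ vanishes. The next proposition shows that $\varphi$ is nevertheless not negligible on average.

\begin{prop}\label{prop:limsup}
For every non-constant $p\in\Z[n]$ with $p(0)=0$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\varphi(p(n))>0.
\]
\end{prop}

\begin{proof}
Let $\delta=\deg p$. By \eqref{eq:mk} we can fix $J\in\N$ such that
\[
\sum_{j>J}\frac{8\delta q_{j-1}}{m_j}\leq\frac14
\]
and no $m_j$ with $j>J$ divides the leading coefficient of $p$. Put $P(n)=p(q_Jn)$. All values of $P$ are divisible by $q_J$, and $P$ has degree $\delta$ modulo each prime $m_j$ with $j>J$.

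For large even $k$, let $L_k$ be the largest integer such that $|P(n)|\leq q_k/4$ for all $1\leq n\leq L_k$. Then $L_k$ has the order of $q_k^{1/\delta}$, so $L_k/q_{k-1}\to\infty$ by \eqref{eq:mk}. Take $k>J$ even and so large that $L_k\geq16\delta q_{k-1}$.

Fix $x\in C$. For each $j$ we count the $n\in\{1,\ldots,L_k\}$ for which the $j$-th digit of $t^{P(n)}x$ is $1$ or $2$. For $j\leq J$ there are none, since $t^{P(n)}$ does not change the first $J$ digits. For $j>k$ there are none, by Lemma \ref{lem:digits}(c). For $J<j\leq k$, \eqref{eq:bad} confines $P(n)$ to a set of at most $4q_{j-1}$ residues modulo $q_j$.
\begin{itemize}
\item If $J<j<k$, reduction modulo the prime $m_j$ confines $n$ to at most $4\delta q_{j-1}$ classes modulo $m_j$. Since $m_j\leq L_k$, this allows at most $8\delta q_{j-1}L_k/m_j$ values of $n$. The sum over these $j$ is at most $L_k/4$.
\item If $j=k$, the bound $|P(n)|\leq q_k/4$ leaves at most $4q_{k-1}$ possible values of $P(n)$. This allows at most $4\delta q_{k-1}\leq L_k/4$ values of $n$.
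\end{itemize}

So for at least $L_k/2$ values of $n$, the point $t^{P(n)}x$ has no digit $1$ or $2$. It is then fixed by $h$, and belongs to $t^{P(n)}C\cap ht^{P(n)}C$. Integrating over $x\in C$ and using \eqref{eq:varphi}, we obtain
\[
\sum_{n=1}^{q_JL_k}\varphi(p(n))\geq\sum_{n=1}^{L_k}\varphi(P(n))\geq\frac{L_k}2.
\]
Hence the upper limit is at least $1/(2q_J)$.
\end{proof}

\subsection{Construction of the systems $(X,\X,\mu,T)$ and $(X,\X,\mu,S)$}
Let $(X,\X,\mu)$ be the Poisson point process on $Y$ with intensity $\lambda$. For $E\subset Y$ of finite measure, the number $\mathcal N_E$ of points in $E$ has the Poisson law with mean $\lambda(E)$, and the configurations in disjoint sets are independent. An invertible map $g$ preserving $\lambda$ moves the points of a configuration, and so induces an invertible map $g_*$ preserving $\mu$. The correspondence $g\mapsto g_*$ is a homomorphism. Define
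\[
T=t_*^{-1},\qquad S=s_*^{-1}=h_*Th_*,\qquad A=\{\mathcal N_C=0\}.
\]
Since $g_*A=\{\mathcal N_{gC}=0\}$, for every $n\in\Z$ we have
\begin{equation}\label{eq:corr}
\mu(T^{-n}A\cap S^{-n}A)=e^{-\lambda(t^nC\cup s^nC)}=e^{\varphi(n)-2}.
\end{equation}

\begin{prop}\label{prop:wm}
$T$ and $S$ are weakly mixing and have zero entropy.
\end{prop}

\begin{proof}
The two maps are conjugate, so we consider $T$. Call $\{w\}\times\prod_{i>j}C_i$, where $w\in D_1\times\cdots\times D_j$, a \emph{basic set}. The events which depend on finitely many $\mathcal N_E$ with $E$ basic are dense in $\X$. Let $B,B'$ be two such events, and let $k\to\infty$ through even integers.

By Lemma \ref{lem:digits}(a), $t^{q_k}Y_{k-1}$ is disjoint from $Y_{k-1}$. So $T^{-q_k}B$ and $B'$ are independent for large $k$. Thus $T$ is mixing along a sequence, and therefore has no non-constant eigenfunction.

Let $E$ be basic and $k$ large. By Proposition \ref{prop:odometer}(c), $t^{q_{k-1}}$ maps $x\in E$ into $E$ unless $x_k\in\{4,5,k+2,k+3\}$. Hence $\lambda(E\triangle t^{q_{k-1}}E)\leq8\lambda(E)/k$. As $\mu(\mathcal N_E\neq\mathcal N_{E'})\leq\lambda(E\triangle E')$, it follows that $\mu(B\triangle T^{-q_{k-1}}B)\to0$. By density this holds for every $B\in\X$. Consequently, for every finite partition $\alpha$,
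\[
h_\mu(T,\alpha)\leq H_\mu\big(\alpha\mid T^{-q_{k-1}}\alpha\big)\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $p$ have degree $\delta\geq1$ and leading coefficient $\pm\ell$, where $\ell>0$. By \eqref{eq:corr} we have to show that
\[
\Phi(N):=\frac1N\sum_{n=1}^N\big(e^{\varphi(p(n))}-1\big)
\]
has no limit. Since $e^\varphi-1\geq\varphi$, Proposition \ref{prop:limsup} gives $\limsup\Phi(N)>0$.

For even $k$ put
\[
N_k=\big\lfloor(0.7\,q_k/\ell)^{1/\delta}\big\rfloor,\qquad M_k=\big\lfloor(0.8\,q_k/\ell)^{1/\delta}\big\rfloor.
\]
When $k$ is large and $N_k<n\leq M_k$, we have $0.6\,q_k\leq|p(n)|\leq0.9\,q_k$. By Lemma \ref{lem:digits}(b) these $n$ contribute nothing, so
\[
\Phi(M_k)=\frac{N_k}{M_k}\,\Phi(N_k),\qquad\frac{N_k}{M_k}\longrightarrow\Big(\frac78\Big)^{1/\delta}<1.
\]
A limit of the bounded sequence $\Phi$ would therefore be $0$. Hence there is no limit.

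The group $\langle T,S\rangle$ is a quotient of $\langle t,s\rangle$, so its growth is subexponential by Theorem \ref{thm:growth}. If its growth were polynomial, the averages \eqref{eq:double} would converge, as explained in the introduction. This contradicts the case $p(n)=n$. Together with Proposition \ref{prop:wm}, this proves the theorem. \qed

\section{Non-recurrence and divergence in Grigorchuk groups}\label{sec:grig}

In this section and in the appendix, $a$ and $K=\{1,b,c,d\}$ are the generators of $G_\omega$. Exactly two homomorphisms occur infinitely often in $\omega$, and we name the elements of $K$ so that their kernels are $\{1,b\}$ and $\{1,c\}$. A \textbf{subquotient} of a group is a quotient of one of its subgroups. The following form of the branching property of $G_\omega$ is proved in Appendix \ref{app}.

\begin{prop}\label{prop:reduction}
There is a shift $\omega'=(\omega_{j+1},\omega_{j+2},\ldots)$ of $\omega$, in which only these two homomorphisms occur, such that $G_{\omega'}\times G_{\omega'}$ is a subquotient of $G_\omega$.
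\end{prop}

Put $\Gamma=G_{\omega'}$. It is enough to construct the actions in Theorems \ref{thm:rec} and \ref{thm:four} for $\Gamma\times\Gamma$ or for $\Gamma$, because of the usual co-induction. Indeed, such an action on $(X,\mu)$ is also an action of a subgroup $L\leq G_\omega$. Consider the maps $\Psi:G_\omega\to X$ with $\Psi(l\gamma)=l\Psi(\gamma)$ for $l\in L$. Give them the law under which the values at a set of coset representatives are independent with law $\mu$. The formula $(g\Psi)(\gamma)=\Psi(\gamma g)$ defines a measure preserving action of $G_\omega$. The map $\Psi\mapsto\Psi(1)$ is an $L$-equivariant factor map onto $(X,\mu)$, and we pull back sets and functions along it.

\subsection{Construction of the space of sites $V$}
Let $\xi=111\ldots$, and let $H\leq\Gamma$ consist of the elements which are the identity on a neighbourhood of $\xi$. Our sites are the points of the countable set of germs
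\[
V=\Gamma/H.
\]
Write $o\in V$ for the trivial coset. The map $\pr(gH)=g\xi$ is well defined and equivariant. Germs were used by Erschler \cite{Ers04} to study random walks on these groups. Finally, put $u=ad$.

\begin{lemma}\label{lem:germs}
\begin{enumerate}[label=(\alph*)]
\item The four points $eo$, $e\in K$, are distinct.
\item If $v\in V$ and $\pr(v)\neq\xi$, then $v$ is fixed by $b$ or by $c$.
\item If $n\neq0$, then $\pr(u^no)\neq\xi$. In particular the points $u^no$, $n\in\Z$, are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each $e\in K\setminus\{1\}$ has $\omega'_j(e)=1$ for infinitely many $j$. By \eqref{eq:grig} it moves points arbitrarily close to $\xi$, so $e\notin H$.

(b) Let $v=gH$. The point $g\xi$ begins with $1^{j-1}0$ for some $j$. One element $e\in\{b,c\}$ lies in the kernel of $\omega'_j$, and so is the identity on the cylinder of this prefix. Then $g^{-1}eg\in H$, which means that $ev=v$.

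(c) Every odd power of $u$ flips the first digit. Since $\omega'_j(d)=1$ for all $j$, we have $u^2(1y)=1\,u'(y)$, where $u'$ is the element $ad$ of the group of the shifted sequence. By induction, if $n=2^jr$ with $r$ odd, then $u^n\xi$ begins with $1^j0$.
\end{proof}

Let $\Sigma=(\Z/2\Z)^V$ be the space of sceneries, with the uniform product measure and the action $(g\sigma)(v)=\sigma(g^{-1}v)$.

\subsection{Proof of Theorem \ref{thm:rec}}
As in Furstenberg's example \cite[p.~40]{Fur81} and in \cite{KS24}, we make the two transformations demand opposite values from one site. For $e\in\{b,c\}$ let
\[
A_e=\{\sigma\in\Sigma:\ \sigma(o)=0,\ \sigma(eo)=1\}.
\]
This set has measure $\frac14$ by Lemma \ref{lem:germs}(a). For every $n\in\Z$,
\[
u^nA_e\subset\{\sigma:\sigma(u^no)=0\},\qquad(eue)^nA_e\subset\{\sigma:\sigma(eu^no)=1\}.
\]
So $u^nA_e$ and $(eue)^nA_e$ are disjoint whenever $e$ fixes $u^no$. By parts (b) and (c) of Lemma \ref{lem:germs}, for each $n\neq0$ this happens for $e=b$ or for $e=c$.

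Let $\Gamma\times\Gamma$ act on $\Sigma\times\Sigma$, and set
\[
T=(u,u),\qquad S=(bub,cuc),\qquad A=A_b\times A_c.
\]
Then $A$ has measure $\frac1{16}$, and $T^nA\cap S^nA=\emptyset$ for all $n\neq0$. Co-induction gives the required action of $G_\omega$.

In this action $\langle T,S\rangle$ is a subquotient of $G_\omega$, so its growth is subexponential. It is not polynomial, because double recurrence fails. \qed

\subsection{Proof of Theorem \ref{thm:four}}
We write $F$ into a scenery along the orbit of $o$, and read it back with the element $1+b+c+d$ of the group algebra. The cancellation used below is familiar from the study of non-Hausdorff groupoids of germs, where it goes back to Nekrashevych; see \cite{CEP19,SS23}.

Let $\sigma_F\in\Sigma$ be the indicator of $\{u^{-n}o:n\in F\}$. We claim that for every $n\in\Z$,
\begin{equation}\label{eq:rankone}
\sum_{e\in K}eu^n\sigma_F=1_F(n)\cdot1_{Ko}.
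\end{equation}
The value of the left hand side at $v$ is $\sum_{e\in K}(u^n\sigma_F)(ev)$. If $\pr(v)\neq\xi$, the terms cancel in pairs by Lemma \ref{lem:germs}(b). If $\pr(v)=\xi$, then all the points $ev$ lie over $\xi$. By Lemma \ref{lem:germs}(c), $u^n\sigma_F$ vanishes at every point over $\xi$ other than $o$, and its value at $o$ is $1_F(n)$. Together with Lemma \ref{lem:germs}(a), this gives \eqref{eq:rankone}.

Let $M\leq\Sigma$ be the countable group spanned by the translates $g\sigma_F$, $g\in\Gamma$. Let $X=\operatorname{Hom}(M,\{-1,1\})$, with its Haar measure $\mu$ and the action $(gx)(\sigma)=x(g^{-1}\sigma)$. For $\sigma\in M$ put $\chi_\sigma(x)=x(\sigma)$. Then $\chi_\sigma\circ g^{-1}=\chi_{g\sigma}$, and $\int\chi_\sigma\,d\mu=0$ unless $\sigma=0$.

Index the four transformations and functions by $e\in K$, and set
\[
T_e=eu^{-1}e,\qquad f_e=\chi_{e\sigma_F}.
\]
Then $f_e\circ T_e^n=\chi_{eu^n\sigma_F}$. By \eqref{eq:rankone}, the product of these four functions is a non-trivial character when $n\in F$, and is identically $1$ when $n\notin F$. Integration and co-induction complete the proof. \qed

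\appendix
\section{Proof of Proposition \ref{prop:reduction}}\label{app}

Let $\Gamma_j$ be the Grigorchuk group of $(\omega_{j+1},\omega_{j+2},\ldots)$, so that $\Gamma_0=G_\omega$. The elements which preserve the first digit form a subgroup $\Gamma_j^+$, generated by $K$ and $aKa$. We write them as pairs $(g_0,g_1)\in\Gamma_{j+1}\times\Gamma_{j+1}$, where $g(xy)=x\,g_x(y)$. By \eqref{eq:grig}, for $e\in K$,
\[
e=\big(a^{\omega_{j+1}(e)},e\big),\qquad aea=\big(e,a^{\omega_{j+1}(e)}\big).
\]
So the projection $\pi_j:\Gamma_j^+\to\Gamma_{j+1}$ to the second coordinate is onto. In particular every $\Gamma_j$ is a subquotient of $G_\omega$.

Choose $i\geq1$ such that $\omega_i(c)=0$ and $\omega_j(d)=1$ for all $j\geq i$. Let $N_i$ be the normal closure of $c$ in $\Gamma_i$. In $\Gamma_{i-1}$ we have $c=(1,c)$. Conjugating by $\Gamma_{i-1}^+$ and then by $a$, we see that
\[
N_i\times N_i\leq\Gamma_{i-1}.
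\]
For $j\geq i$ put $N_{j+1}=\pi_j(N_j\cap\Gamma_j^+)$. By induction, $N_j$ is a normal subgroup of $\Gamma_j$ which contains $c$, and it is a subquotient of $N_i$. It is therefore enough to find $j\geq i$ with $N_j=\Gamma_j$.

If $\omega_{j+1}(c)=1$, then $N_j$ contains $aca=(c,a)$, so $a\in N_{j+1}$. This happens for infinitely many $j$. If $N_j$ contains $a$ or $ad$, then it contains
\[
a\cdot dad=(ad)^2=(da,ad),
\]
so $ad\in N_{j+1}$. Hence $ad\in N_j$ for all large $j$. Thus some $N_j$ contains $a$, $ad$ and $c$, and these elements generate $\Gamma_j$. \qed

\begin{thebibliography}{HSY24b}

\bibitem[Aus24]{Aus24}
T.~Austin. Non-convergence of some non-commuting double ergodic averages. arXiv:2407.08630, 2024.

\bibitem[BP09]{BP09}
L.~Bartholdi and F.~Pochon. On growth and torsion of groups. \emph{Groups Geom. Dyn.}, 3:525--539, 2009.

\bibitem[BL02]{BL02}
V.~Bergelson and A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.}, 147:429--470, 2002.

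\bibitem[BL04]{BL04}
V.~Bergelson and A.~Leibman. Failure of the Roth theorem for solvable groups of exponential growth. \emph{Ergodic Theory Dynam. Systems}, 24:45--53, 2004.

\bibitem[CEP+19]{CEP19}
L.~O. Clark, R.~Exel, E.~Pardo, A.~Sims and C.~Starling. Simplicity of algebras associated to non-Hausdorff groupoids. \emph{Trans. Amer. Math. Soc.}, 372:3669--3712, 2019.

\bibitem[CL84]{CL84}
J.-P. Conze and E.~Lesigne. Th\'eor\`emes ergodiques pour des mesures diagonales. \emph{Bull. Soc. Math. France}, 112:143--175, 1984.

\bibitem[Ers04]{Ers04}
A.~Erschler. Boundary behavior for groups of subexponential growth. \emph{Ann. of Math. (2)}, 160:1183--1210, 2004.

\bibitem[Fra20]{Fra20}
D.~Francoeur. On the subexponential growth of groups acting on rooted trees. \emph{Groups Geom. Dyn.}, 14, 2020. arXiv:1702.08047.

\bibitem[FH23]{FH23}
N.~Frantzikinakis and B.~Host. Multiple recurrence and convergence without commutativity. \emph{J. Lond. Math. Soc. (2)}, 107:1635--1659, 2023.

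\bibitem[Fur81]{Fur81}
H.~Furstenberg. \emph{Recurrence in ergodic theory and combinatorial number theory}. Princeton University Press, 1981.

\bibitem[Gri84]{Gri84}
R.~I. Grigorchuk. Degrees of growth of finitely generated groups and the theory of invariant means. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 48:939--985, 1984.

\bibitem[Gro81]{Gro81}
M.~Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 53:53--73, 1981.

\bibitem[HSY24a]{HSY24a}
W.~Huang, S.~Shao and X.~Ye. A counterexample on multiple convergence without commutativity. arXiv:2407.10728, 2024.

\bibitem[HSY24b]{HSY24b}
W.~Huang, S.~Shao and X.~Ye. A counterexample on polynomial multiple convergence without commutativity. \emph{Bull. Soc. Math. France}, 152:149--168, 2024.

\bibitem[KS24]{KS24}
Z.~Kosloff and S.~Sanadhya. Multidimensional local limit theorem in deterministic systems and an application to non-convergence of polynomial multiple averages. arXiv preprint, September 2024.

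\bibitem[KS25]{KS25}
Z.~Kosloff and S.~Sanadhya. Counterexamples to double recurrence for non-commuting deterministic transformations. arXiv:2507.15528, 2025.

\bibitem[Kuc26]{Kuc26}
B.~Kuca. Joint ergodicity -- 40 years on. arXiv:2603.18974, 2026.

\bibitem[Lei98]{Lei98}
A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.}, 8:853--931, 1998.

\bibitem[Mil68]{Mil68}
J.~Milnor. Growth of finitely generated solvable groups. \emph{J. Differential Geometry}, 2:447--449, 1968.

\bibitem[Oxt52]{Oxt52}
J.~C. Oxtoby. Ergodic sets. \emph{Bull. Amer. Math. Soc.}, 58:116--136, 1952.

\bibitem[Ryz24a]{Ryz24a}
V.~V. Ryzhikov. Non-commuting transformations with non-converging 2-fold ergodic averages. arXiv:2407.13741, 2024.

\bibitem[Ryz24b]{Ryz24b}
V.~V. Ryzhikov. Non-recurrence and divergent $(p(n),q(n))$-averages for deterministic automorphisms. arXiv:2410.11787, 2024.

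\bibitem[SS23]{SS23}
B.~Steinberg and N.~Szak\'acs. On the simplicity of Nekrashevych algebras of contracting self-similar groups. \emph{Math. Ann.}, 386:1391--1428, 2023.

\bibitem[Wal12]{Wal12}
M.~N. Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math. (2)}, 175:1667--1688, 2012.

\end{thebibliography}

\end{document}
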